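\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\usepackage[top=1in, bottom=1.25in, left=1.25in, right=1.25in]{geometry}
\usepackage{parskip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\apart}{\mathscr{A}}
\newcommand{\hH}{\hat{\mathrm{H}}}
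\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}
\setlength{\parindent}{0pt}
\title[Base change via fixed-point subgroups]{Base change for supercuspidal representations via fixed-point subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent Let $\bG$ be any connected reductive group over a non-archimedean local field $F$. For all but finitely many primes $\ell$, we construct the base change of every supercuspidal representation of $\bG(F)$ along the cyclic extension $E/F$ of degree $\ell$. We prove Shintani's character identity for it, and show that every Galois-stable supercuspidal representation of $\bG(E)$ is obtained. Nothing is assumed about the residual characteristic. The main step is an equivalence between the category of mod-$\ell$ representations of $\bG(F)$ and the product of the Galois-stable mod-$\ell$ blocks of $\bG(E)$.
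\end{abstract}
\maketitle

Let $\bG$ be a connected reductive group over a non-archimedean local field $F$ of residual characteristic $p$, and let $E/F$ be a cyclic extension of prime degree $\ell$, with Galois group $\Gamma=\langle\sigma\rangle$. Langlands functoriality predicts a lifting from representations of $\bG(F)$ to $\Gamma$-stable representations of $\bG(E)$, governed by an identity between characters and twisted characters. This problem has been approached from two directions. The older one uses the trace formula. Following work of Saito and Shintani, it solves the problem for $\mathbf{GL}_2$ \cite{Lan}, for $\mathbf{GL}_n$ \cite{AC,HL}, and for some other particular groups; see for example \cite{ChF}. For a general group, twisted endoscopy transfers stable virtual characters \cite{MW}, but does not say what becomes of a single irreducible representation.

The second approach, due to Treumann and Venkatesh \cite{TV}, applies to every group but requires coefficients of characteristic $\ell$. It descends a representation of $\bG(E)$ to $\bG(F)$ by taking its Tate cohomology under $\Gamma$. Feng has shown that this is compatible with semisimple mod-$\ell$ Langlands parameters, and that a mod-$\ell$ lift exists in the sense of such parameters \cite{Feng1,Feng2}. Tate cohomology has been computed for families of representations of $\mathbf{GL}_n$ by Ronchetti \cite{Ron} and by Dhar and Nadimpalli \cite{DN1,DN2}. The result closest to ours is that of Cotner and Feng \cite{CF}. When $\bG$ is tamely ramified, $p$ does not divide the order of the Weyl group and $\ell$ is large, they lift the representations arising from Yu's construction, compatibly with Fargues--Scholze parameters on inertia.

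For small $p$ there is no comparable list of supercuspidal representations to work with. To our knowledge, the existence of a lift satisfying the character identity has not been established for a general group in any prime degree. We establish it here for supercuspidal representations of every $\bG$, in all but finitely many prime degrees.

Our starting point is an idea of Latham and Nevins \cite{LN}. They consider a finite group $\Gamma$ of automorphisms of order prime to $p$, and show that the semisimple character $(H_+,\theta)$ of a $\Gamma$-stable datum restricts to a semisimple character $(H_+^\Gamma,\theta|_{H_+^\Gamma})$ of the fixed-point subgroup. The mechanism is that, for a coprime action, taking fixed points commutes with products and quotients of compact groups. This mechanism does not depend on Yu's construction. If $\ell$ is prime to the pro-order of $\bG(E)$, then the operation $(J,\theta)\mapsto(J^\Gamma,\theta|_{J^\Gamma})$ is equally well behaved for \emph{every} $\Gamma$-stable compact subgroup $J$, and Tate cohomology carries it out for all $J$ at once (Lemma~\ref{lem:restrict}). This lets us compare representations of the two groups without knowing any types for them.

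The precise condition on $\ell$ is \eqref{eq:hyp} below. It excludes finitely many primes and forces $E/F$ to be unramified. For the split group of type $\mathbf{E}_8$, for instance, it says that $\ell$ does not divide $|\mathbf{E}_8(\mathbb{F}_q)|$, where $\mathbb{F}_q$ is the residue field. Write $\Nm\delta=\delta\,\sigma(\delta)\cdots\sigma^{\ell-1}(\delta)$ for $\delta\in\bG(E)$.

\begin{maintheorem}[Theorem~\ref{thm:main}]
Assume \eqref{eq:hyp}. To each irreducible supercuspidal complex representation $\pi$ of $\bG(F)$ are canonically attached an irreducible supercuspidal representation $\Pi$ of $\bG(E)$ and an isomorphism $I\colon\Pi\to\Pi\circ\sigma$, with $I^\ell=\pm1$, such that
\[\Theta_{\Pi,I}(\delta)=\Theta_\pi(\gamma)\]
whenever $\Nm\delta$ is conjugate in $\bG(E)$ to a strongly regular element $\gamma\in\bG(F)$. Every $\Gamma$-stable irreducible supercuspidal representation $\Pi$ arises in this way, and $\Pi$ determines $\pi$ up to twisting by an unramified character of order dividing $\ell$.
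\end{maintheorem}

In particular, $\pi\mapsto\Pi$ is a bijection when $\bG$ is semisimple. Some condition on $\ell$ is needed, since a supercuspidal representation of $\mathbf{GL}_\ell(F)$ may lift to a principal series.

The theorem is an analogue of the Glauberman correspondence for finite groups \cite{Gla}. That correspondence has been applied to types for $\mathbf{GL}_n$ by Bushnell and Henniart \cite{BH}, and is related to Tate cohomology and to Shintani descent in \cite{Cot}. Our passage from $\Pi$ to $\pi$ adapts the block-theoretic treatment of it by Alperin \cite{Alp} and Dade \cite{Dade}. The existence of $\Pi$, on the other hand, meets an obstacle with no finite counterpart: one must rule out that $\pi$ comes from a non-cuspidal block of $\bG(E)$. We do so by showing that $\Gamma$ acts trivially on the endomorphism algebra of a suitable generator of each $\Gamma$-stable block. This determines the Tate cohomology of all irreducible representations, cuspidal or not.

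\begin{maintheorem}[Theorem~\ref{thm:equiv}]
Assume \eqref{eq:hyp}. Tate cohomology is an equivalence from the product of the $\Gamma$-stable blocks of smooth $\overline{\mathbb{F}}_\ell$-representations of $\bG(E)$ to the category of all smooth $\overline{\mathbb{F}}_\ell$-representations of $\bG(F)$. In particular, it is a bijection from the $\Gamma$-stable irreducible representations of $\bG(E)$ to the irreducible representations of $\bG(F)$.
\end{maintheorem}

Three matters are not settled here. We do not treat the finitely many excluded degrees, and so we treat no ramified extension. We do not lift non-cuspidal discrete series in characteristic zero. Finally, one expects that $I^\ell=1$ always, and we prove this only when $\pi$ is generic.

After fixing notation in Section~\ref{S:notation}, we describe in Section~\ref{S:lattices} the integral forms of cuspidal representations and the blocks that they generate. Section~\ref{S:stable} descends the $\Gamma$-stable ones to the fixed-point subgroup. The equivalence of categories is proved in Section~\ref{S:blocks}, and base change is deduced from it in Section~\ref{S:lift}.

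\section{Notation}\label{S:notation}

Let $F$ be a non-archimedean local field of any characteristic, with uniformizer $\varpi$ and residue field of cardinality $q$, a power of $p$. Let $\bG$ be a connected reductive $F$-group. Given a maximal $F$-torus $\bT$, let $\Omega\subset\Aut(X^*(\bT))$ be the finite group generated by the absolute Weyl group and the image of the absolute Galois group. Up to isomorphism it is independent of $\bT$. Throughout, $\ell$ is a prime such that
\begin{equation}\label{eq:hyp}
\ell\nmid 2p|\Omega|,\qquad\text{and}\qquad \ell\nmid q^d-1\ \text{ whenever $d$ is the order of an element of $\Omega$.}
\end{equation}
Since $\ell\nmid p(q-1)$, the only cyclic extension $E/F$ of degree $\ell$ is the unramified one. Fix a generator $\sigma$ of $\Gamma=\mathrm{Gal}(E/F)$. The letter $K$ stands for either $F$ or $E$, and we write $G_K=\bG(K)$, and likewise for subgroups.

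Fix a maximal $F$-split torus $\bS$ and a minimal parabolic $F$-subgroup containing it. These determine the standard parabolic subgroups $\bQ=\bM\bN$ and their opposites $\bM\bar{\bN}$. Let $M_K^1\subset M_K$ be the common kernel of the absolute values of the $K$-rational characters of $\bM$. A character of $M_K$ is \emph{unramified} if it is trivial on $M_K^1$. Let $\Lambda_M\subset M_F$ be the lattice of elements $\lambda(\varpi)$, for $\lambda$ an $F$-rational cocharacter of the centre of $\bM$, and put $\Lambda=\Lambda_G$.

Let $k=\overline{\mathbb{F}}_\ell$ and let $\cO$ be its ring of Witt vectors. This is a complete discrete valuation ring with uniformizer $\ell$. It contains all roots of unity of order prime to $\ell$, and no non-trivial $\ell$th root of unity. Fix an embedding $\cO\hookrightarrow\C$. For an $\cO$-module $X$, put $\bar X=X/\ell X$.

All representations are smooth, with coefficients in $R\in\{\cO,k,\C\}$. We write $X_N$ for coinvariants, and induction is unnormalized. We use the basic theory of \cite[I, II.2]{Vig}, including Schur's lemma for irreducible representations of $G_K$ over $k$, and the following three results.

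\begin{enumerate}[(A)]
\item \emph{Compactness} \cite[II.2.7]{Vig}. Call a representation $X$ of $M_K$ or $M_K^1$ \emph{cuspidal} if its coinvariants under the unipotent radical of every proper parabolic subgroup of $M_K$ vanish. Then, for $v\in X$ and $J$ an open pro-$p$ subgroup, the function $g\mapsto e_Jgv$ has compact support modulo the centre. Here $e_J$ denotes averaging over $J$.
\item \emph{Second adjointness} \cite[Cor.~1.3]{DHKM}. Over any $\Z[1/p]$-algebra, $\Ind_{Q_K}^{G_K}$ is left adjoint to the twist of $X\mapsto X_{\bar N_K}$ by an unramified modulus character.
\item \emph{The geometric lemma} \cite[II.2.18--19]{Vig}. If $X$ is a cuspidal representation of $M_K$, then the double cosets $Q_Kw^{-1}Q'_K$ define a filtration of $(\Ind_{Q_K}^{G_K}X)_{N'_K}$. With $w$ normalizing $\bS$, the corresponding graded piece vanishes unless ${}^w\bM\subset\bM'$. In that case it is parabolically induced from an unramified twist of ${}^wX$, by means of the integral of $f(w^{-1}n)$ over $(N'_K\cap{}^wQ_K)\backslash N'_K$.
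\end{enumerate}

\section{Cuspidal lattices and blocks}\label{S:lattices}

This section concerns the groups $G_F$ and $G_E$ separately. Its two propositions are in substance known from the theory of banal primes, due to Vign\'eras \cite{Vig} and to Dat, Helm, Kurinczuk and Moss \cite{DHKM2}. We give proofs because we need them in a precise form over $\cO$.

\begin{lemma}\label{lem:banal}
Let $\bM$ be a standard Levi subgroup.
\begin{enumerate}[(i)]
\item Every $E$-rational character or central cocharacter of $\bM$ is $F$-rational, and $\bS$ is a maximal $E$-split torus of $\bG$.
\item The index of $\Lambda_MM_K^1$ in $M_K$ is finite and prime to $\ell$.
\item Compact subgroups of $M_K$ and of $M_K/\Lambda_M$ have pro-order prime to $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bT$ be a maximal $F$-torus of $\bM$. The degree of its splitting field divides $|\Omega|$, so the absolute Galois groups of $E$ and $F$ have the same image in $\Aut(X^*(\bT))$. This gives the first part of (i). The derived group of the centralizer of $\bS$ is anisotropic, so by \cite{BT} its simply connected cover is a product of groups $\Res_{F'/F}\mathbf{SL}_1(D)$, with $D$ a central division algebra over $F'$. Both $[F':F]$ and the degree of $D$ divide $|\Omega|$. Hence $D\otimes_FE$ is a division algebra, and (i) follows.

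Let $\Omega_M\subset\Omega$ be the analogue of $\Omega$ for $\bM$. The rational characters of $\bM$ form the lattice $X^*(\bT)^{\Omega_M}$, and $M_K/M_K^1$ embeds in its dual. Moreover $\Lambda_M\cong X_*(\bT)^{\Omega_M}$. These two lattices of invariants are in perfect duality once $|\Omega|$ is inverted, which proves (ii).

A compact subgroup of $G_E$ has an open pro-$p$ subgroup, so for (iii) it is enough, by (ii), to show that $G_E$ has no element of order $\ell$. Such an element would be semisimple and so lie in a maximal $E$-torus. The splitting field $E'$ of this torus would contain a primitive $\ell$th root of unity. As $\mathrm{Gal}(E'/E)$ embeds in $\Omega$, the residue degree of $E'/E$ divides the order $d$ of an element of $\Omega$. Then $1\equiv q^{\ell d}\equiv q^d\pmod\ell$, contrary to \eqref{eq:hyp}.
\end{proof}

Thus $G_E$ and $G_F$ have the same standard parabolic subgroups and the same relative Weyl group, whose elements have representatives in $G_F$.

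Let $H$ be either $M_K^1$ or $M_K/\Lambda_M$. Choose a Haar measure for which the compact open subgroups have volume in $\Z_{(\ell)}^\times$, and let $\cH(R)=C_c^\infty(H,R)$ be the Hecke algebra. The group $H$ acts on the reduced building of $M_K$ with compact open stabilizers. It has finitely many orbits on facets, each of which meets the apartment $\apart$ of $\bS$.

For each integer $r\geq0$, Schneider and Stuhler \cite[I.2]{SS} attach canonically to every facet $\cF$ an open pro-$p$ subgroup $U_\cF=U_\cF^{(r)}$ of $M_K^1$. It is normal in the stabilizer $H_\cF$, and shrinks to $1$ as $r$ grows. By \cite[\S2.2, Thm.~2.12]{MS}, if $\Sigma$ is a finite convex subcomplex and $x$ is a vertex of $\Sigma$, then
\begin{equation}\label{eq:MS}
\sum_{\cF\subset\Sigma}(-1)^{\dim\cF}e_{U_\cF}e_{U_x}=e_{U_x}
\end{equation}
as $\Z[1/p]$-valued measures. The building is an increasing union of such subcomplexes.

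\begin{lemma}\label{lem:proj}
Let $X$ be a cuspidal representation of $H$ on a free $R$-module, generated by $X^{U_x}$ for some vertex $x$. Then $X$ is projective, and
\begin{equation}\label{eq:id}
\sum_{\cF}(-1)^{\dim\cF}e_{U_\cF}=\mathrm{id}_X .
\end{equation}
\end{lemma}

\begin{proof}
By (A), the sum is finite on each vector. It commutes with $H$, and is the identity on $X^{U_x}$ by \eqref{eq:MS}. This proves \eqref{eq:id}, which exhibits $X$ as a direct summand of $\bigoplus_\cF X^{U_\cF}$. The latter is a sum of representations $\cInd_{H_\cF}^HX^{U_\cF}$, and these are projective by Lemma~\ref{lem:banal}(iii).
\end{proof}

\begin{definition}
A \emph{cuspidal lattice} for $H$ is a representation $L$ over $\cO$ such that $L^J$ is free of finite rank for every compact open subgroup $J$, and $\bar L$ is irreducible and cuspidal.
\end{definition}

If $J_1\supset J_2\supset\cdots$ is a basis of compact open subgroups, then $L$ is the direct sum of $L^{J_1}$ and the modules $(e_{J_{n+1}}-e_{J_n})L$. In particular it is free over $\cO$. Let $L^\vee$ be its smooth dual, and regard $L\otimes L^\vee$ as an algebra of finite-rank operators on $L$. There are $H\times H$-equivariant maps
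\[m_L\colon L\otimes L^\vee\to\cH(\cO),\qquad a_L\colon\cH(\cO)\to L\otimes L^\vee,\]
where $m_L(v\otimes\lambda)(g)=\lambda(g^{-1}v)$ and $a_L(f)$ is the action of $f$ on $L$.

\begin{proposition}\label{prop:lattices}
Let $L$ and $L'$ be non-isomorphic cuspidal lattices for $H$.
\begin{enumerate}[(i)]
\item $L$ is finitely generated, cuspidal and projective. Moreover $\End_H(L)=\cO$ and $\Hom_H(L,L')=0$.
\item $a_Lm_L$ is multiplication by a unit of $\cO$, and $a_{L'}m_L=0$.
\item For $r$ large, there is a facet $\cF\subset\apart$ such that $\rk L^{U_\cF}$ is prime to $\ell$.
\item The maps $L\mapsto\bar L$ and $L\mapsto L\otimes\C$ are bijections from isomorphism classes of cuspidal lattices to those of irreducible cuspidal representations of $H$ over $k$ and over $\C$, respectively.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $r$ so large that $\bar L^{U_x}\neq0$ for a vertex $x$. By Nakayama's lemma, applied to each $L^J$, the lattice $L$ is generated by $L^{U_x}$. Hence for any cuspidal lattice $L''$ the module $\Hom_H(L,L'')$ is free of finite rank. Its reduction embeds in $\Hom_H(\bar L,\bar L'')$, which gives the second sentence of (i).

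To see that $L$ is cuspidal, let $X$ be the representation $\cInd_{M_K^1}^{M_K}L$ or $L$ of $M_K$, according to the choice of $H$. A proper Jacquet module of $X$ is $\ell$-divisible, since $\bar X$ is cuspidal. By (B), its invariants under a compact open subgroup have the form $\Hom_{M_K}(Y,X)$ for some $Y$. This has no non-zero divisible submodule, as $X$ is free over $\cO$. So the Jacquet module vanishes, and Lemma~\ref{lem:proj} completes the proof of (i).

For $\phi\in L\otimes L^\vee$, the integral $\int_Hg\phi g^{-1}dg$ is defined on each vector by (A), and lies in $\End_H(L)=\cO$. It is an invariant linear form in $\phi$, so by (i) it equals $c\tr(\phi)$ for some $c\in\cO$. Now
\[a_Lm_L(v\otimes\lambda)(v')=\int_H\lambda(g^{-1}v)\,gv'\,dg=c\,\lambda(v')v,\]
so $a_Lm_L=c$. For $v'\in L'$ the same integral, as a function of $v$, is an $H$-map $L\to L'$, and hence vanishes. Grouping the terms of \eqref{eq:id} into orbits gives
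\[c\sum_{\cF}(-1)^{\dim\cF}\frac{\rk L^{U_\cF}}{\vol(H_\cF)}=1,\]
with $\cF$ running over representatives in $\apart$. This proves (ii) and (iii).

Let $V$ be an irreducible cuspidal representation over $k$. It is admissible by (A) and projective by Lemma~\ref{lem:proj}, so $V\cong\cH(k)b_1$ for an idempotent $b_1$. Lift $b_1$ to compatible idempotents $b_n\in\cH(\cO)/\ell^n$, and put $L_n=(\cH(\cO)/\ell^n)b_n$. Then $L=\bigcup_J\varprojlim_nL_n^J$ is a cuspidal lattice with $L/\ell^nL=L_n$. If $L''$ is another one reducing to $V$, the projectivity of the $L_n$ over $\cO/\ell^n$ gives compatible maps $L_n\to L''/\ell^nL''$ lifting the identity of $V$. Their limit is an isomorphism by Nakayama's lemma. This is the first bijection.

By (ii), each $a_L$ is surjective, and the $L\otimes\C$ are irreducible and pairwise non-isomorphic. Suppose that some irreducible cuspidal complex representation is not among them. Call $f\in\cH(R)$ a cusp form if $\int_Nf(ng)\,dn=0$ for all $g$ and all unipotent radicals $N$ of proper parabolic subgroups; equivalently, its left translates span a cuspidal representation. A matrix coefficient of the missing representation is a cusp form killed by every $a_L$. These are linear conditions defined over $\cO$, so there is such a cusp form $f\in\cH(\cO)$ with $\bar f\neq0$. The span of the left translates of $\bar f$ has an irreducible cuspidal quotient $\bar L$, which splits off by projectivity. A copy of $\bar L$ in $\cH(k)$ consists of matrix coefficients of $\bar L$, so lies in the image of $m_L$ modulo $\ell$. By (ii) it is not killed by $a_L$, a contradiction.
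\end{proof}

A \emph{cuspidal pair} over $K$ consists of a standard Levi subgroup $\bM$ and an isomorphism class of cuspidal lattices $L$ for $M_K^1$. Two pairs are in the same \emph{class} if they are conjugate under $G_K$. Each class is finite, and by Proposition~\ref{prop:lattices}(iv) the classes correspond to the usual inertial equivalence classes. For a pair $(\bM,L)$ and a class $\fs$, put
\[X(L)=\cInd_{M_K^1}^{M_K}L,\qquad P(L)=\Ind_{Q_K}^{G_K}X(L),\qquad P_\fs=\bigoplus_{(\bM,L)\in\fs}P(L).\]
Note that $X(L)$ is isomorphic to each of its unramified twists.

\begin{proposition}\label{prop:blocks}
Each $P_\fs$ is projective. There is a decomposition $\Rep_k(G_K)=\prod_\fs\Rep_k^\fs(G_K)$ such that $Y\mapsto Y\otimes_{\End(\bar P_\fs)}\bar P_\fs$ is an equivalence from right $\End(\bar P_\fs)$-modules to $\Rep_k^\fs(G_K)$. Every object of $\Rep_k(G_K)$ has finite projective dimension.
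\end{proposition}

\begin{proof}
By (B) we have $\Hom_{G_K}(P(L),V)=\Hom_{M_K^1}(L,V_{\bar N_K})$. This functor of $V$ is exact and commutes with direct sums. Given $V\neq0$ over $k$, choose $\bM$ minimal with $V_{\bar N_K}\neq0$. This Jacquet module is cuspidal, so it has some $\bar L$ as an $M_K^1$-subquotient, and then $\Hom(\bar P(L),V)\neq0$. Hence the $\bar P_\fs$ are a family of small projective generators.

Suppose that $\Hom(\bar P(L),\bar P(L'))\neq0$. By Frobenius reciprocity, some graded piece in (C) has a non-zero map to $\bar X(L')$. By (B) this piece is not properly induced. So ${}^w\bM=\bM'$ and ${}^wL$ is $M'_K$-conjugate to $L'$. Thus there are no non-zero maps between distinct $\bar P_\fs$, and the decomposition follows from Morita theory.

Finally, tensor $V$ with the cellular chain complex of the extended building. This gives a finite resolution of $V$ by sums of representations compactly induced from compact open subgroups, and these are projective by Lemma~\ref{lem:banal}(iii).
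\end{proof}

We refer to the factors $\Rep_k^\fs(G_K)$ as blocks.

\section{$\Gamma$-stable cuspidal lattices}\label{S:stable}

We first record some consequences of the coprimality of the action. The next lemma plays the role of \cite[Lem.~4.3]{LN}.

\begin{lemma}\label{lem:coprime}
Let $\Gamma$ act continuously on a profinite group $J$ of pro-order prime to $\ell$, and let $J'$ be a $\Gamma$-stable open normal subgroup. Then $(J/J')^\Gamma=J^\Gamma/J'^\Gamma$, and $[J:J']\equiv[J^\Gamma:J'^\Gamma]\pmod\ell$.
\end{lemma}

\begin{proof}
A $\Gamma$-stable coset of $J'$ is an inverse limit of finite $\Gamma$-sets of cardinality prime to $\ell$, so it has a fixed point. The remaining cosets fall into orbits of size $\ell$.
\end{proof}

\begin{lemma}\label{lem:fixed}
Let $\bM$ be a standard Levi subgroup. Then $\Gamma$ fixes the apartment $\apart$ in the reduced building of $M_E$ pointwise. Moreover $(M_E^1)^\Gamma=M_F^1$, $(M_E/\Lambda_M)^\Gamma=M_F/\Lambda_M$ and $M_E=M_FM_E^1$.
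\end{lemma}

\begin{proof}
The element $\sigma$ acts on $\apart$ by an affine map of finite order with trivial linear part, and hence trivially. The first equality follows from Lemma~\ref{lem:banal}(i). If $\sigma(m)=m\lambda$ with $\lambda\in\Lambda_M$, then $\lambda^\ell=1$ and so $\lambda=1$, which gives the second. Let $J\subset M_E/\Lambda_M$ be the stabilizer of a chamber of $\apart$. Since $M_E^1$ is transitive on chambers, $J$ surjects onto $M_E/\Lambda_MM_E^1$. The group $\Gamma$ acts trivially on this quotient by Lemma~\ref{lem:banal}(i). By Lemma~\ref{lem:coprime}, $J^\Gamma$ also surjects onto it.
\end{proof}

In particular, $G_E$ and $G_F$ have the same unramified characters.

Put $\nu=1+\sigma+\cdots+\sigma^{\ell-1}$. The Tate cohomology groups of an $\cO[\Gamma]$-module $X$ are the $k$-vector spaces
\[\hH^0(X)=\ker(\sigma-1)/\nu X,\qquad\hH^1(X)=\ker(\nu)/(\sigma-1)X.\]
They are indexed by $\Z/2$, commute with filtered colimits, and vanish on induced modules. Let $H$ be $M_E$, $M_E^1$ or $M_E/\Lambda_M$. A \emph{$\Gamma$-action} on a representation $X$ of $H$ is an extension of $X$ to $H\rtimes\Gamma$. Given one, each $\hH^i(X)$ is a representation of $H^\Gamma$. For a character $\theta$ of a subgroup $J$, let $X^{J,\theta}$ be the $\theta$-isotypic submodule.

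\begin{lemma}\label{lem:restrict}
Let $X$ be a representation of $H\rtimes\Gamma$ over $\cO$. Let $J\subset H$ be a $\Gamma$-stable compact subgroup and $\theta\colon J\to\cO^\times$ a $\Gamma$-invariant smooth character. Then
\[\hH^i(X^{J,\theta})=\hH^i(X)^{J^\Gamma,\,\theta|_{J^\Gamma}}.\]
\end{lemma}

\begin{proof}
The projector onto $X^{J,\theta}$ commutes with $\Gamma$. We show that it induces the projector attached to $(J^\Gamma,\theta|_{J^\Gamma})$ on $\hH^i(X)$. Let $v$ represent a class, and let $J'\subset\ker\theta$ be a $\Gamma$-stable open normal subgroup of $J$ fixing $v$. The projection of $v$ is
\[[J:J']^{-1}\sum_{j\in J/J'}\theta(j)^{-1}jv.\]
A free $\Gamma$-orbit in $J/J'$ contributes a multiple of $\sum_t\sigma^t(j)v=\sum_t\sigma^t(j\sigma^{-t}v)$. If $\sigma v=v$, this is $\nu(jv)$. If $\nu v=0$, it is congruent to $j\nu v=0$ modulo $(\sigma-1)X$. So only the fixed cosets contribute to the class, and Lemma~\ref{lem:coprime} finishes the proof.
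\end{proof}

\begin{remark}
When $(J,\theta)$ is the semisimple character of a $\Gamma$-stable truncated datum for $\Res_{E/F}\bG$, the pair on the right is the semisimple character for $G_F$ given by \cite[Thm.~4.4]{LN}.
\end{remark}

The second part of the next lemma is due to Treumann and Venkatesh \cite[\S3.3]{TV}; for the first, compare \cite{DN2}.

\begin{lemma}\label{lem:functors}
\leavevmode
\begin{enumerate}[(i)]
\item Let $\bN$ be the unipotent radical of a parabolic $F$-subgroup of $\bM$, and let $\psi\colon N_E\to\cO^\times$ be a $\Gamma$-invariant smooth character, possibly trivial. For $X$ as above, the quotient map to the twisted coinvariants induces $\hH^i(X)_{N_F,\psi}\cong\hH^i(X_{N_E,\psi})$.
\item Let $Q\subset H$ be the trivial subgroup, or let $H=G_E$ and $Q=Q_E$. For a representation $X$ of $Q\rtimes\Gamma$, restriction of functions induces $\hH^i(\cInd_Q^HX)\cong\cInd_{Q^\Gamma}^{H^\Gamma}\hH^i(X)$.
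\end{enumerate}
\end{lemma}

\begin{proof}
The group $N_E$ is an increasing union of $\Gamma$-stable compact subgroups $J$, and $X_{N_E,\psi}$ is the colimit of the $X^{J,\psi}$ under the projectors. So (i) follows from Lemma~\ref{lem:restrict}.

In (ii) we have $(Q\backslash H)^\Gamma=Q^\Gamma\backslash H^\Gamma$, and restriction to this closed subset is a surjection onto $\cInd_{Q^\Gamma}^{H^\Gamma}X$. Its kernel consists of the sections with compact support in the complement, where $\Gamma$ acts freely. The kernel is therefore a filtered union of induced $\Gamma$-modules, and has no Tate cohomology. It remains to note that $\cInd_{Q^\Gamma}^{H^\Gamma}$ is exact.
\end{proof}

\begin{lemma}\label{lem:kunneth}
Let $Y$ be an $\cO[\Gamma]$-module that is free of finite rank over $\cO$.
\begin{enumerate}[(i)]
\item $\tr(\sigma\mid Y)=\dim\hH^0(Y)-\dim\hH^1(Y)$, and this integer is congruent to $\rk Y$ modulo $\ell$.
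\item For every $\cO[\Gamma]$-module $Y'$ and $n\in\Z/2$, the cup product is an isomorphism
\[\bigoplus_{i\in\Z/2}\hH^i(Y)\otimes_k\hH^{n-i}(Y')\to\hH^n(Y\otimes_\cO Y').\]
\end{enumerate}
\end{lemma}

\begin{proof}
By the long exact sequence and the five lemma, if either statement holds for two terms of a short exact sequence of such modules $Y$, then it holds for the third. Both hold for $\cO$ and for $\cO[\Gamma]$, and hence for $\cO[\Gamma]/(\nu)$. The last ring is a discrete valuation ring, because $\ell$ is a uniformizer of $\cO$. In general, $Y^\Gamma$ is a sum of copies of $\cO$, and $Y/Y^\Gamma$ is a torsion-free, hence free, module over $\cO[\Gamma]/(\nu)$.
\end{proof}

We can now descend cuspidal lattices. Let $H$ be $M_E^1$ or $M_E/\Lambda_M$. We call a representation \emph{$\Gamma$-stable} if it is isomorphic to its twist by $\sigma$.

\begin{proposition}\label{prop:descent}
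Let $L$ be a $\Gamma$-stable cuspidal lattice for $H$.
\begin{enumerate}[(i)]
\item $L$ has a unique $\Gamma$-action, and $\hH^i(L)\neq0$ for exactly one $i=i(L)\in\Z/2$.
\item $\T L=\hH^{i(L)}(L)$ is an irreducible cuspidal representation of $H^\Gamma$ over $k$.
\item The isomorphism class of $\T L$ determines that of $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose an $\cO$-linear automorphism $B$ of $L$ with $Bh=\sigma(h)B$ for all $h\in H$. Then $B^\ell$ is a scalar $b\in\cO^\times$. By Proposition~\ref{prop:lattices}(iii) there is a facet $\cF\subset\apart$ such that $n=\rk L^{U_\cF}$ is prime to $\ell$. The group $U_\cF$ is $\Gamma$-stable by Lemma~\ref{lem:fixed}, so $B$ preserves $L^{U_\cF}$. Taking determinants there shows that $b^n$, and hence $b$, is an $\ell$th power. Rescaling $B$ gives a $\Gamma$-action. It is unique because $\cO$ has no non-trivial $\ell$th root of unity.

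Give $L^\vee$ the dual action. By Lemma~\ref{lem:kunneth}(i), applied to the direct summands $L^{U_\cF}$ and $(L^\vee)^{U_\cF}$, both $L$ and $L^\vee$ have non-zero Tate cohomology. The maps $m_L$ and $a_L$ commute with $\Gamma$, so $L\otimes L^\vee$ is a direct summand of $\cH(\cO)$ as a representation of $(H\times H)\rtimes\Gamma$. By Lemma~\ref{lem:functors}(ii),
\[\hH^0(\cH(\cO))=C_c^\infty(H^\Gamma,k),\qquad\hH^1(\cH(\cO))=0.\]
Since $L$ is a direct sum of $\Gamma$-stable submodules of finite rank, Lemma~\ref{lem:kunneth}(ii) applies to $L\otimes L^\vee$. In degree $1$ it gives $\hH^i(L)\otimes\hH^{1-i}(L^\vee)=0$ for both $i$. So the cohomology of $L$ and of $L^\vee$ lies in one and the same degree $i$, proving (i).

Put $V=\hH^i(L)$ and $V'=\hH^i(L^\vee)$. These are admissible by Lemma~\ref{lem:restrict}, and $V$ is cuspidal by Lemma~\ref{lem:functors}(i). In degree $0$ we obtain an $H^\Gamma\times H^\Gamma$-equivariant injection
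\begin{equation}\label{eq:inj}
V\otimes V'\hookrightarrow C_c^\infty(H^\Gamma,k).
\end{equation}
Evaluation at $1$ defines an invariant pairing $\langle\ ,\ \rangle$, and \eqref{eq:inj} sends $v\otimes v'$ to the function $g\mapsto\langle g^{-1}v,v'\rangle$. By injectivity, no two non-zero subrepresentations of $V$ and $V'$ are orthogonal. Hence the pairing is non-degenerate, and $V'$ is the contragredient of $V$. A proper subrepresentation of $V$ then has a non-zero annihilator in $V'$, and so is zero. This proves (ii).

The image of \eqref{eq:inj} is the space of matrix coefficients of $V$, so it depends only on the isomorphism class of $V$. For non-isomorphic $\Gamma$-stable lattices $L_1$ and $L_2$, the map $m_{L_1}\oplus m_{L_2}$ is an equivariantly split injection by Proposition~\ref{prop:lattices}(ii). The two images are therefore linearly independent, which proves (iii).
\end{proof}

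\section{Blocks associated to $\Gamma$-stable cuspidal lattices}\label{S:blocks}

The group $\Gamma$ permutes the classes of cuspidal pairs over $E$, and permutes the blocks of $\Rep_k(G_E)$ accordingly. Our aim in this section is to match the $\Gamma$-stable blocks with the blocks of $\Rep_k(G_F)$.

\begin{lemma}\label{lem:class}
If $\fs$ is a $\Gamma$-stable class, then the pairs in $\fs$ are all $\Gamma$-stable, and they are conjugate to one another under $G_F$.
\end{lemma}

\begin{proof}
Fix $\bM$ occurring in $\fs$. The lattices $L$ with $(\bM,L)\in\fs$ form one orbit under $N_{G_E}(\bM)/\Lambda_MM_E^1$. This group has order prime to $\ell$, by Lemma~\ref{lem:banal}(ii) and because $N_{G_E}(\bM)/M_E$ is a subquotient of the absolute Weyl group. So $\Gamma$ fixes some $L$ in the orbit. An element of $G_E$ conjugating $\bM$ to a standard Levi subgroup lies in $N_{G_F}(\bS)M_E$, which is contained in $G_FM_E^1$ by Lemma~\ref{lem:fixed}. Both assertions follow.
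\end{proof}

Fix a $\Gamma$-stable class $\fs$. The constructions of Proposition~\ref{prop:descent} commute with conjugation by $G_F$. Hence $i=i(L)$ is constant on $\fs$, and we write $\T=\hH^i$. Identify cuspidal lattices for $M_F^1$ with their reductions. By Lemma~\ref{lem:class} and Proposition~\ref{prop:descent}(iii), the map $(\bM,L)\mapsto(\bM,\T L)$ is a bijection from $\fs$ onto a class $\fs^\Gamma$ of pairs over $F$, and $\fs\mapsto\fs^\Gamma$ is injective.

The $\Gamma$-action on $L$ induces $\Gamma$-actions on $X(L)$ and $P(L)$. By Lemma~\ref{lem:fixed} there is a decomposition
\begin{equation}\label{eq:X}
X(L)=\bigoplus_{m\in M_F/M_F^1}{}^mL
\end{equation}
of representations of $M_E^1\rtimes\Gamma$. Thus $\T X(L)=\cInd_{M_F^1}^{M_F}\T L$, and Lemma~\ref{lem:functors}(ii) gives
\begin{equation}\label{eq:TP}
\T P_\fs\cong\bar P_{\fs^\Gamma},\qquad\hH^{i+1}(P_\fs)=0.
\end{equation}

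\begin{proposition}\label{prop:end}
Every element of $A=\End_{G_E}(P_\fs)$ commutes with $\Gamma$, and $\T$ induces an isomorphism of algebras $\bar A\to\End_{G_F}(\bar P_{\fs^\Gamma})$.
\end{proposition}

\begin{proof}
Let $Y$ and $Y'$ be representations of a group $H$, each with a $\Gamma$-action. Say that $(Y,Y')$ is \emph{good} if $\Gamma$ acts trivially on $\Hom_H(Y,Y')$ and $\T$ induces an isomorphism
\[\Hom_H(Y,Y')\otimes_\cO k\to\Hom_{H^\Gamma}(\T Y,\T Y').\]
We must show that $(P(L),P(L'))$ is good for all $(\bM,L)$ and $(\bM',L')$ in $\fs$.

Suppose first that $\bM=\bM'$. The module $\Hom_{M_E^1}(L,L')$ is free of rank at most one, so $\Gamma$ acts on it trivially. If it is non-zero, it is generated by an isomorphism, which $\T$ takes to an isomorphism. If it is zero, then $\T L\not\cong\T L'$. So $(L,L')$ is good by Proposition~\ref{prop:descent}. Frobenius reciprocity and \eqref{eq:X} give
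\[\Hom_{M_E}(X(L),X(L'))=\bigoplus_{m\in M_F/M_F^1}\Hom_{M_E^1}(L,{}^mL'),\]
and likewise over $F$. Hence $(X(L),X(L'))$ is good.

In general, put $Z=P(L)_{N'_E}$ and consider the filtration (C), with representatives $w\in G_F$. It is $\Gamma$-stable, since each double coset is. As $\dim\bM=\dim\bM'$, the non-zero graded pieces are the $X({}^wL)$ with ${}^w\bM=\bM'$. These identifications commute with $\Gamma$, because $\sigma$ fixes $w$ and preserves Haar measures and unramified characters.

Each $X({}^wL)$ is projective. Therefore $\Hom_{M'_E}(X({}^wL),Z)$ has a finite $\Gamma$-stable filtration with graded pieces $\Hom_{M'_E}(X({}^wL),X({}^{w'}L))$. These are torsion-free, and $\Gamma$ acts trivially on them by the previous case. A unipotent automorphism of finite order of a torsion-free $\cO$-module is the identity. So every $M'_E$-map $X({}^wL)\to Z$ commutes with $\Gamma$. Splitting the filtration by projectivity, we obtain an isomorphism
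\[Z\cong\bigoplus_wX({}^wL)\]
of representations of $M'_E\rtimes\Gamma$. It follows that $(Z,X(L'))$ is good.

Finally, composition with evaluation at $1$ gives isomorphisms
\begin{align*}
\Hom_{G_E}(P(L),P(L'))&\cong\Hom_{M'_E}(Z,X(L')),\\
\Hom_{G_F}(\T P(L),\T P(L'))&\cong\Hom_{M'_F}(\T Z,\T X(L')),
\end{align*}
where the second uses both parts of Lemma~\ref{lem:functors}. The first commutes with $\Gamma$. They are compatible with $\T$, because restriction of functions to $G_F$ commutes with evaluation at $1$. Hence $(P(L),P(L'))$ is good.
\end{proof}

Since $P_\fs$ is projective, we have $\End_{G_E}(\bar P_\fs)=\bar A$. Every $V\in\Rep_k^\fs(G_E)$ is canonically $\Hom(\bar P_\fs,V)\otimes_{\bar A}\bar P_\fs$, and by the proposition we may let $\Gamma$ act through the second factor. We call this the \emph{canonical action}. It commutes with all $G_E$-maps. If $V$ is irreducible, it is the only $\Gamma$-action on $V$, by Schur's lemma and the absence of non-trivial $\ell$th roots of unity in $k$.

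\begin{theorem}\label{thm:equiv}
The map $\fs\mapsto\fs^\Gamma$ is a bijection from the $\Gamma$-stable classes over $E$ to the classes over $F$. For the canonical action, $\hH^0$ and $\hH^1$ are isomorphic equivalences of categories
\[\prod_{\fs\ \Gamma\text{-stable}}\Rep_k^\fs(G_E)\longrightarrow\Rep_k(G_F),\]
taking $\Rep_k^\fs(G_E)$ to $\Rep_k^{\fs^\Gamma}(G_F)$. They induce a bijection from the $\Gamma$-stable irreducible representations of $G_E$ over $k$ to the irreducible representations of $G_F$ over $k$.
\end{theorem}

\begin{proof}
Let $\fs$ be $\Gamma$-stable. Multiplication by $\ell$ is injective on $P_\fs$ and zero on its Tate cohomology, so there are exact sequences
\begin{equation}\label{eq:bock}
0\to\hH^j(P_\fs)\to\hH^j(\bar P_\fs)\to\hH^{j+1}(P_\fs)\to0.
\end{equation}
By \eqref{eq:TP}, we get $\hH^j(\bar P_\fs)\cong\bar P_{\fs^\Gamma}$ for both $j$, compatibly with $G_F$ and $\bar A$. For a right $\bar A$-module $Y$, we thus have natural maps
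\[\beta_Y^j\colon Y\otimes_{\bar A}\bar P_{\fs^\Gamma}\to\hH^j(Y\otimes_{\bar A}\bar P_\fs).\]
By Propositions~\ref{prop:blocks} and \ref{prop:end}, the two tensor product functors are equivalences onto $\Rep_k^{\fs^\Gamma}(G_F)$ and $\Rep_k^\fs(G_E)$. In particular they are exact.

We show that the $\beta_Y^j$ are isomorphisms by induction on the projective dimension of $Y$, which is finite. This is clear for free modules, and hence for projective ones. Otherwise take an exact sequence $0\to Y_1\to Y_0\to Y\to0$ with $Y_0$ projective. By induction the claim holds for $Y_0$ and $Y_1$. Hence
\[\hH^j(Y_1\otimes_{\bar A}\bar P_\fs)\to\hH^j(Y_0\otimes_{\bar A}\bar P_\fs)\]
is injective for both $j$. The connecting maps therefore vanish, and the cokernel is $\hH^j(Y\otimes_{\bar A}\bar P_\fs)$. So $\beta_Y^j$ is an isomorphism. This shows that $\hH^0$ and $\hH^1$ are isomorphic equivalences $\Rep_k^\fs(G_E)\to\Rep_k^{\fs^\Gamma}(G_F)$.

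It remains to see that every class over $F$ has the form $\fs^\Gamma$. Decompose the left regular representation into blocks, as $C_c^\infty(G_E,k)=\bigoplus_\fs V_\fs$, and let $\Gamma$ act on it through its action on $G_E$. The summands with $\fs$ not $\Gamma$-stable are permuted freely, and contribute no Tate cohomology. If $\fs$ is $\Gamma$-stable, then $\sigma$ acts on $V_\fs$ as the product of its canonical action and a $G_E$-automorphism $z$. These two commute, so $z^\ell=1$, that is, $(z-1)^\ell=0$. On the graded pieces of the finite filtration by the $(z-1)^tV_\fs$, the action is the canonical one. By the long exact sequence, $\hH^0(V_\fs)$ lies in $\Rep_k^{\fs^\Gamma}(G_F)$. Lemma~\ref{lem:functors}(ii) now gives
\[C_c^\infty(G_F,k)=\hH^0(C_c^\infty(G_E,k))\in\prod_{\fs\ \Gamma\text{-stable}}\Rep_k^{\fs^\Gamma}(G_F).\]
Every irreducible representation of $G_F$ is a quotient of the left-hand side, so every block occurs on the right.

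For the last assertion, a $\Gamma$-stable irreducible representation lies in a $\Gamma$-stable block. Conversely, every object of such a block has a $\Gamma$-action and so is $\Gamma$-stable.
\end{proof}

\section{Lifting representations to $G_E$}\label{S:lift}

We now return to complex coefficients. We define the lift by comparing $\Gamma$-stable compact open subgroups with their fixed points, and then deduce the pointwise character identity.

\begin{definition}\label{def:lift}
Let $\pi$ and $\Pi$ be irreducible supercuspidal complex representations of $G_F$ and $G_E$, and let $I$ be an invertible operator with $I\Pi(g)=\Pi(\sigma(g))I$ for all $g\in G_E$. We call $(\Pi,I)$ a \emph{lift} of $\pi$ if
\begin{equation}\label{eq:lift}
\tr\big(\Pi(u)I\mid\Pi^J\big)=\tr\big(\pi(u^\ell)\mid\pi^{J^\Gamma}\big)
\end{equation}
for every $u\in G_F$ that is compact modulo the centre, and every $\Gamma$-stable compact open subgroup $J\subset G_E$ normalized by $u$.
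\end{definition}

If $(\Pi,I)$ is a lift of $\pi$ and $\chi$ is unramified, then $(\Pi\otimes\chi^\ell,I)$ is a lift of $\pi\otimes\chi$. Every irreducible representation has an unramified twist that is trivial on $\Lambda$, so we first work with $H=G_E/\Lambda$ and $H^\Gamma=G_F/\Lambda$. An element of $G_K$ is compact modulo the centre exactly when its image in $G_K/\Lambda$ lies in a compact subgroup.

\begin{proposition}\label{prop:bijection}
There is a bijection $\pi\mapsto\Pi$ from the irreducible supercuspidal representations of $H^\Gamma$ to the $\Gamma$-stable ones of $H$, such that $(\Pi,I)$ is a lift of $\pi$ for some $I$ with $I^\ell=\pm1$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:descent}, the map $L\mapsto\T L$ is an injection from $\Gamma$-stable cuspidal lattices for $H$ to irreducible cuspidal representations of $H^\Gamma$ over $k$. We claim that it is surjective. Let $V_0$ be such a representation. By Theorem~\ref{thm:equiv}, $V_0=\hH^0(V)$ for an irreducible $V$ in a $\Gamma$-stable block $\Rep_k^\fs(G_E)$. The Levi subgroup of $\fs^\Gamma$, and hence that of $\fs$, is $\bG$. So $V$ is cuspidal. The group $\Lambda$ acts on $V$ and on $\hH^0(V)$ by the same scalars, and hence trivially. Thus $V=\bar L$ for a unique cuspidal lattice $L$ for $H$, which is $\Gamma$-stable by uniqueness. The sequence \eqref{eq:bock}, with $L$ in place of $P_\fs$, gives $\T L\cong V_0$.

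Let $\varphi$ be the Frobenius automorphism of $\cO$, which raises roots of unity to the $\ell$th power. Extension of scalars along $\varphi$ is a permutation $L_0\mapsto L_0^\varphi$ of the cuspidal lattices for $H^\Gamma$. Match $L_0$ with $L$ when $\T L$ is the reduction of $L_0^\varphi$. By Proposition~\ref{prop:lattices}(iv), this gives a bijection between the representations $\pi=L_0\otimes\C$ and $\Pi=L\otimes\C$. Put $\epsilon=(-1)^{i(L)}$ and $I=\epsilon\sigma$, so that $I^\ell=\epsilon$.

Let $u$ and $J$ be as in Definition~\ref{def:lift}. By Lemma~\ref{lem:banal}(iii), $u$ acts on $L^J$ and on $(L_0^\varphi)^{J^\Gamma}$ with finite order prime to $\ell$. These modules are therefore direct sums of eigenspaces $Y_\zeta$ and $Y'_\zeta$, respectively, for roots of unity $\zeta\in\cO$. Each $Y_\zeta$ is $\Gamma$-stable. By Lemma~\ref{lem:restrict}, its Tate cohomology lies in degree $i(L)$, and is the $\zeta$-eigenspace of $u$ on $(\T L)^{J^\Gamma}$, namely $\bar Y'_\zeta$. Lemma~\ref{lem:kunneth}(i) gives $\tr(\sigma\mid Y_\zeta)=\epsilon\rk Y'_\zeta$. Hence
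\[\tr(uI\mid L^J)=\sum_\zeta\zeta\rk Y'_\zeta=\varphi\big(\tr(u\mid L_0^{J^\Gamma})\big)=\tr(u^\ell\mid L_0^{J^\Gamma}).\qedhere\]
\end{proof}

Recall that $\delta$ and $g\delta\sigma(g)^{-1}$ are said to be $\sigma$-conjugate, and that $(\delta\sigma)^\ell=\Nm\delta$ in $G_E\rtimes\Gamma$.

\begin{lemma}\label{lem:norm}
\leavevmode
\begin{enumerate}[(i)]
\item If $\Nm\delta$ is compact modulo the centre, then $\delta$ is $\sigma$-conjugate to an element of $G_F$ that is compact modulo the centre.
\item Strongly regular semisimple elements of $G_F$ that are conjugate in $G_E$ are conjugate in $G_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $\delta\sigma$ topologically generates a compact abelian subgroup of $H\rtimes\Gamma$. By Lemma~\ref{lem:banal}(iii), it is a commuting product $us$, where $u\in H$ is compact and $s\in H\sigma$ has order $\ell$. The element $s$ fixes a point $x$ of the reduced building, and after conjugating by $H$ we may assume that $x\in\apart$. Then $\langle s\rangle$ and $\Gamma$ are Sylow $\ell$-subgroups of the profinite group $H_x\rtimes\Gamma$. After a further conjugation, $s=\sigma$. Now $u\in H^\Gamma=G_F/\Lambda$, which proves (i).

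The obstruction in (ii) lies in $H^1(\Gamma,\bT(E))$, where the maximal $F$-torus $\bT$ is the centralizer of one of the elements. This group is killed by $\ell$. It also embeds in $H^1(F,\bT)$, which is killed by $|\Omega|$. So it is trivial.
\end{proof}

The distribution $f\mapsto\tr(\Pi(f)I)$ is given by a locally constant function $\Theta_{\Pi,I}$ on the set of $\delta$ with $\Nm\delta$ regular semisimple. This is \cite{Clo} in characteristic zero and \cite{Lem} in general, and it extends Harish-Chandra's theorem for the character $\Theta_\pi$. The function $\Theta_{\Pi,I}$ is invariant under $\sigma$-conjugation.

\begin{theorem}\label{thm:main}
Let $\pi$ be an irreducible supercuspidal complex representation of $G_F$.
\begin{enumerate}[(i)]
\item $\pi$ has a lift $(\Pi,I)$, which is unique up to isomorphism.
\item Every $\Gamma$-stable irreducible supercuspidal representation of $G_E$ occurs in a lift. The representations with the same $\Pi$ as $\pi$ are the $\pi\otimes\chi$, for $\chi$ unramified with $\chi^\ell=1$.
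\item Let $\delta\in G_E$ have strongly regular semisimple norm. If $\Nm\delta$ is conjugate in $G_E$ to $\gamma\in G_F$, then $\Theta_{\Pi,I}(\delta)=\Theta_\pi(\gamma)$. If there is no such $\gamma$, then $\Theta_{\Pi,I}(\delta)=0$.
\item $I^\ell=\pm1$. If $\bG$ is quasi-split and $\pi$ is generic, then $\Pi$ is generic and $I^\ell=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
The existence statements in (i) and (ii) follow from Proposition~\ref{prop:bijection} by twisting, since every unramified character is an $\ell$th power. For the rest we may assume that $\pi$ is trivial on $\Lambda$.

Taking $u\in\Lambda$ and $J$ small in \eqref{eq:lift}, and comparing with $u=1$, shows that the central characters in any lift satisfy $\omega_\Pi=\omega_\pi^\ell$ on $\Lambda$. So if $(\Pi,I)$ is a lift of $\pi$, then $\Pi$ is trivial on $\Lambda$. Let $\pi'$ correspond to $\Pi$ under Proposition~\ref{prop:bijection}, so that $(\Pi,cI)$ is a lift of $\pi'$ for some scalar $c$. Let $C$ be a compact open subgroup of $H^\Gamma$. The map $u\mapsto u^\ell$ is a bijection of $C$, and $C$ normalizes arbitrarily small $\Gamma$-stable groups $J$. Hence \eqref{eq:lift} shows that the distribution character of $\pi'$ is $c$ times that of $\pi$ on $C$. Both distributions are supported on the union of the groups $C$ \cite{Del}. By linear independence of characters, $\pi'\cong\pi$ and $c=1$. This proves (i) and the first assertion of (iv).

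If $\Pi$ also occurs in a lift of $\pi''$, then $\omega_{\pi''}^\ell=1$ on $\Lambda$. By Lemma~\ref{lem:banal}(ii), $\omega_{\pi''}|_\Lambda$ extends to an unramified character $\chi$ with $\chi^\ell=1$. The previous paragraph applies to $\pi''\otimes\chi^{-1}$, and shows that it is isomorphic to $\pi$. This proves (ii).

For (iii), suppose first that $\Nm\delta$ is compact modulo the centre. By Lemma~\ref{lem:norm}, an element $\gamma$ exists, and we may assume that $\delta=u\in G_F$ and $\gamma=u^\ell$. For small $J$, the two sides of \eqref{eq:lift} are then $\Theta_{\Pi,I}(\delta)$ and $\Theta_\pi(\gamma)$.

Otherwise both characters vanish, by the following form of Deligne's argument. Extend $\Pi$ to $H\rtimes\Gamma$, with $\sigma$ acting as $\pm I$, and let $y$ be the image of $\delta\sigma$ in this group. By \cite[Lem.~1]{Wil}, there are arbitrarily small compact open subgroups of the form $J=J_-J_+$, where $J_\pm$ are closed subgroups with $yJ_-y^{-1}\subset J_-$ and $y^{-1}J_+y\subset J_+$. Since $e_J=e_{J_-}e_{J_+}$, we have $(e_Jye_J)^n=e_Jy^ne_J$ for all $n\geq1$. The powers of $y$ leave every compact set, so $e_Jye_J$ is nilpotent on $\Pi$ by (A). Its trace is therefore zero, and for small $J$ this trace is $\pm\Theta_{\Pi,I}(\delta)$. The same argument applies to $\pi$ and $\gamma$.

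It remains to treat the generic case of (iv). Let $\bN$ be the unipotent radical of the standard Borel subgroup, and let $\pi$ be generic for $\psi_F=\psi_0\circ\lambda$. Here $\psi_0$ is a non-trivial character of $F$, and $\lambda\colon\bN\to\mathbb{G}_a$ is a non-degenerate $F$-homomorphism. Then $\psi=\psi_0\circ\tr_{E/F}\circ\lambda$ is a $\Gamma$-invariant non-degenerate character of $N_E$, which restricts to $\psi_F^\ell$ on $N_F$.

Let $L_0$ and $L$ be as in the proof of Proposition~\ref{prop:bijection}. They are finitely generated and projective, so their twisted coinvariants embed in modules of $\cO$-valued functions. In particular the non-zero module $(L_0)_{N_F,\psi_F}$ has non-zero reduction, and Lemma~\ref{lem:functors}(i) gives
\[\hH^{i(L)}(L_{N_E,\psi})=(\T L)_{N_F,\psi_F^\ell}\neq0.\]
Thus $L_{N_E,\psi}$ is non-zero and torsion-free, and so $\Pi$ is generic. By uniqueness of Whittaker models \cite{Sha}, this module has rank one. Hence $\Gamma$ acts trivially on it, and its $\hH^1$ vanishes. It follows that $i(L)=0$, so $I^\ell=1$.
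\end{proof}

\begin{remark}
Definition~\ref{def:lift} does not involve $\varpi$ or the embedding $\cO\hookrightarrow\C$. By uniqueness, the lift is independent of both choices. For $\pi$ trivial on $\Lambda$, the construction also shows that the Tate cohomology of the reduction of $\Pi$ is the Frobenius twist of the reduction of $\pi$. This is the relation between base change and Tate cohomology that was studied for $\mathbf{GL}_n$ in \cite{Ron,DN1}.
\end{remark}

\end{document}
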